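\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,dsfont,bm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\AP}{\mathrm{AP}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dom}{\mathrm{Dom}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Mean}{\mathscr{M}}
\newcommand{\Es}{\mathscr{E}}
\newcommand{\Bs}{\mathscr{B}}
\newcommand{\Ns}{\mathscr{N}}
\newcommand{\Os}{\mathscr{O}}
\newcommand{\Ts}{\mathscr{T}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\Ub}{\mathbf{U}}
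\newcommand{\Vb}{\mathbf{V}}
\newcommand{\Wb}{\mathbf{W}}
\newcommand{\Fb}{\mathbf{F}}
\newcommand{\Gb}{\mathbf{G}}
\newcommand{\Rb}{\mathbf{R}}
\newcommand{\Yb}{\mathbf{Y}}
\newcommand{\Zb}{\mathbf{Z}}
\newcommand{\one}{\mathds{1}}
\newcommand{\pt}{\partial}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\wh}{\widehat}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[HWM with almost periodic data]{The half-wave maps equation with almost periodic data: \\ Deift's problem and \\ a topological obstruction to recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the half-wave maps equation $\pt_t \uu = \uu \times |D| \uu$ on the real line, with target $\Ss^2$ or a complex Grassmannian, for almost periodic initial data. G\'erard and Lenzmann proved that periodic data evolve almost periodically in time. We settle whether this extends to almost periodic data, which is the analogue of Deift's problem for KdV. Every smooth almost periodic datum has a global smooth solution that stays almost periodic in space. But whenever the group of admitted frequencies is not cyclic, the generic solution is not almost periodic in time.

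For quasi-periodic data we find a topological obstruction that admits no exceptions. The first moment of the Fourier distribution of the solution moves at a constant velocity, which is determined by the Chern numbers of the underlying map on $\T^\nu$. If one of these numbers is nonzero, then a fixed part of the energy escapes to modes of size $|t|$, the $H^{1/2}(\T^\nu)$-norm grows exactly like $|t|^{1/2}$, and Poincar\'e recurrence fails. This holds for all rationally independent frequencies. A similar obstruction applies to the Heisenberg ferromagnet equation. Our main tool is an explicit formula that expresses the solution through an ordered exponential of half-space Toeplitz operators.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Formulation of the problem}
The half-wave maps equation on the real line reads
$$
\pt_t \uu = \uu \times |D| \uu, \qquad |D| f(x) = \frac{1}{\pi} \, \mathrm{p.v.} \int_\R \frac{f(x)-f(y)}{(x-y)^2} \, dy,
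$$
for a map $\uu : \R \times \R \to \Ss^2$. The integral makes sense whenever $f, f', f''$ are bounded, and $|D| \eu^{i \lambda x} = |\lambda| \eu^{i \lambda x}$. The equation goes back to \cite{ZS, LS} and describes a continuum limit of the classical Haldane--Shastry spin chain. As in \cite{GL25}, we treat the more general equation
\be \label{eq:HWM} \tag{HWM}
\boxed{\pt_t \Ub = -\frac{i}{2} [\Ub, |D| \Ub]}
\ee
for maps with values in the Grassmannian
$$
\Gr = \Gr_k(\C^d) = \{ U \in \C^{d \times d} : U^* = U, \; U^2 = \one_d, \; \Tr \, U = d-2k \},
$$
where $1 \leq k \leq d-1$ are fixed. The target $\Ss^2$ is the case $d=2$, through $\Ub = \uu \cdot \bm{\sigma}$ with the Pauli matrices $\bm{\sigma}$.

G\'erard and Lenzmann found a Lax pair for this equation \cite{GL18}, and an explicit formula for its solutions \cite{GL25, GL26a}. On the circle, they constructed a global flow in the energy space $H^{1/2}$ and proved that every trajectory is almost periodic, hence recurrent and relatively compact \cite{GL26a}. For finite-energy data on the line, a global flow and soliton resolution are obtained in \cite{GL26b, TT}. These works do not cover data that neither decay nor repeat. They also leave open whether general smooth data stay smooth.

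\subsection{Deift's problem}
Smooth periodic solutions of the KdV equation are almost periodic in time \cite{MT}. Deift \cite{De} conjectured that the same is true for almost periodic data. The question can be asked for any integrable PDE, and it has two parts.
\begin{itemize}
\item Is there a global solution that remains almost periodic in space?
\item Is this solution almost periodic in time?
\end{itemize}
For KdV, both answers are positive for small analytic quasi-periodic data with Diophantine frequencies \cite{DG, BDGL}. On the other hand, Chapouto, Killip and Vi\c{s}an \cite{CKV} found a solution that loses spatial almost periodicity. Zhang \cite{Zh} recently constructed smooth limit-periodic data for KdV and the defocusing NLS whose solutions are not almost periodic in time; see also the program in \cite{DLVY}. Global solutions for large non-decaying data were obtained in \cite{Kl} for the defocusing NLS and in \cite{BO} for the Benjamin--Ono equation.

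We answer both questions for \eqref{eq:HWM} with smooth data. The first answer is yes. The second is no for generic data, unless we restrict to a fixed period. Moreover, it is no for \emph{all} data in certain homotopy classes. We are not aware of an earlier topological obstruction to Deift's conjecture.

To state the results, let $C_b^\infty$ be the Fr\'echet space of smooth functions on $\R$ that are bounded together with all derivatives. For a subgroup $\Gamma \subset \R$, we set
$$
\AP_\Gamma = \{ \Ub \in C_b^\infty(\R; \Gr) : \mbox{$\Ub$ is Bohr almost periodic with frequencies in $\Gamma$} \}.
$$
This is a complete metric space with the topology of $C_b^\infty$. In terms of the Bohr--Fourier coefficients $\wh{\Ub}(\lambda)$ and the Frobenius norm $|\cdot|$, we define the Besicovitch norm, the mean energy and the energy norm by
$$
\| \Ub \|_{B^2}^2 = \sum_\lambda |\wh{\Ub}(\lambda)|^2, \quad E[\Ub] = \frac 1 2 \sum_\lambda |\lambda| |\wh{\Ub}(\lambda)|^2, \quad \| \Ub \|_\Es^2 = \| \Ub \|_{B^2}^2 + 2 E[\Ub].
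$$

\subsection{Quasi-periodic maps and Chern numbers}
Let $\T^\nu = (\R/2\pi \Z)^\nu$ and $\om \in \R^\nu$. A map of the form $\Ub(t,x) = \Wb(t, \theta + x \om)$ solves \eqref{eq:HWM} if $\Wb : \R \times \T^\nu \to \Gr$ is a smooth solution of
\be \label{eq:HWMo} \tag{HWM$_\om$}
\pt_t \Wb = -\frac{i}{2} [\Wb, |D| \Wb] \quad \mbox{with} \quad D = -i \om \cdot \nabla.
\ee
We call $\om$ \emph{non-resonant} if $n \cdot \om \neq 0$ for all $n \in \Z^\nu \setminus \{0\}$. In this case $\Wb$ is determined by $\Ub$. The norm of $\Wb$ in $L^2(\T^\nu)$ then equals $\| \Ub \|_{B^2}$, and we also write $E[\Wb]$ and $\| \Wb \|_\Es$ for the quantities above.

The new feature for $\nu \geq 2$ is that $\Wb$ can be homotopically nontrivial. With $\Mean$ denoting the mean over $\T^\nu$, its \emph{Chern numbers} are
\be \label{def:chern}
c_{jl}[\Wb] = \frac{\pi}{4i} \, \Mean \, \Tr \big ( \Wb [\pt_j \Wb, \pt_l \Wb] \big ), \qquad 1 \leq j,l \leq \nu.
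\ee
Up to a sign convention, $c_{jl}$ is the first Chern number of the bundle $\ker(\Wb + \one_d)$ over a coordinate two-torus. Hence it is an integer and a homotopy invariant. For $\Wb = \uu \cdot \bm{\sigma}$, it is the degree $\frac{1}{4\pi} \iint \uu \cdot (\pt_j \uu \times \pt_l \uu) \, d\theta_j \, d\theta_l$. We associate to $\Wb$ and $\om$ the vector $\vv \in \R^\nu$ with components
\be \label{def:v}
v_l = \frac{2}{3\pi} \sum_{j=1}^\nu \om_j \, c_{jl}[\Wb].
\ee
For non-resonant $\om$, integrality shows that $\vv = 0$ only if all Chern numbers vanish.

\section{Main results}

\subsection{Global well-posedness}
We begin with the existence part of Deift's problem, which holds for all bounded smooth data.

\begin{thm}[GWP in $C_b^\infty$] \label{thm:gwp}
For every $\Ub_0 \in C_b^\infty(\R; \Gr)$, there is a unique solution $\Ub \in C^1(\R; C_b^\infty)$ of \eqref{eq:HWM} with $\Ub(0) = \Ub_0$. The flow map $\Phi_t(\Ub_0) = \Ub(t)$ has the following properties.
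\begin{enumerate}
\item[(i)] \underline{Continuity}: $\Phi : \R \times C_b^\infty(\R; \Gr) \to C_b^\infty(\R; \Gr)$ is continuous, and it is bounded on bounded sets.
\item[(ii)] \underline{Spatial almost periodicity}: If $\Ub_0 \in \AP_\Gamma$, then $\Ub(t) \in \AP_\Gamma$ and $E[\Ub(t)] = E[\Ub_0]$ for all $t \in \R$.
\item[(iii)] \underline{Spatial quasi-periodicity}: If $\Ub_0(x) = \Wb_0(x \om)$ with $\Wb_0 \in C^\infty(\T^\nu; \Gr)$ and $\om \in \R^\nu$, then $\Ub(t,x) = \Wb(t, x\om)$, where $\Wb \in C^\infty(\R \times \T^\nu; \Gr)$ solves \eqref{eq:HWMo}.
\end{enumerate}
\end{thm}

No smallness and no Diophantine condition is needed. As a by-product, the case $\nu = 1$ shows that the flow of \cite{GL26a} preserves $C^\infty(\T; \Gr)$.

\subsection{Long-time behavior of solutions}
By \cite[Theorem 2.3]{GL26a} and scaling, all solutions in $\AP_\Gamma$ are almost periodic in time with values in $\Es$ if $\Gamma$ is cyclic. Our second result shows that this characterizes the periodic case.

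\begin{thm}[Generic failure of almost periodicity] \label{thm:generic}
Let $\Gamma \subset \R$ be a subgroup that is not cyclic. Then the set of $\Ub_0 \in \AP_\Gamma$ for which $t \mapsto \Phi_t(\Ub_0)$ is almost periodic with values in $B^2$ is \textbf{meagre} in $\AP_\Gamma$.
\end{thm}

Almost periodicity with values in $L^\infty(\R)$ or in $\Es$ is a stronger property, so it fails as well. The theorem covers quasi-periodic and limit-periodic frequency groups, and it yields counterexamples in every neighborhood of a constant map.

Our third result requires no genericity and is quantitative.

\begin{thm}[Topological obstruction] \label{thm:top}
Let $\om \in \R^\nu$ be non-resonant, and let $\Wb$ solve \eqref{eq:HWMo} with initial datum $\Wb_0 \in C^\infty(\T^\nu; \Gr)$. Then $\| \Wb(t) \|_{H^{1/2}(\T^\nu)}^2 \lesssim 1 + |t|$, and the Fourier coefficients obey the \textbf{quantized drift law}
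\be \label{eq:drift}
\boxed{\sum_{n \cdot \om > 0} n \, |\wh{\Wb}_n(t)|^2 = \sum_{n \cdot \om > 0} n \, |\wh{\Wb}_n(0)|^2 + t \vv}
\ee
for all $t \in \R$, with $\vv$ given by \eqref{def:v}. If some Chern number of $\Wb_0$ is nonzero, then the following properties hold.
\begin{enumerate}
\item[(i)] \underline{Sharp norm growth}: We have $\| \Wb(t) \|_{H^{1/2}(\T^\nu)}^2 \simeq 1 + |t|$. Consequently, $\| \Wb(t) \|_{H^s(\T^\nu)} \gtrsim |t|^s$ for all $s \geq \frac 1 2$.
\item[(ii)] \underline{Energy cascade}: With $\delta = |\vv|/(2d)$ and $L = \| \nabla \Wb_0 \|_{L^\infty}$, we have
$$
\liminf_{|t| \to \infty} \sum_{n \cdot \om > 0, \; |n| \geq \delta |t|} (n \cdot \om) |\wh{\Wb}_n(t)|^2 \; \geq \; \eps_0 := \frac{|\vv|^2}{16 L^2 E[\Wb_0]} > 0.
$$
\item[(iii)] \underline{No recurrence}: Every weak $L^2$-limit point of $\Wb(t)$ as $|t| \to \infty$ has energy at most $E[\Wb_0] - \eps_0$. In particular,
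$$
\liminf_{|t| \to \infty} \| \Wb(t) - \Wb_0 \|_{L^2(\T^\nu)} > 0,
$$
and $\Wb(t)$ has no limit point in $\Es$ as $|t| \to \infty$.
\end{enumerate}
\end{thm}

\begin{remarks*}
1) The topological hypothesis is stable under uniformly small perturbations. For $\nu = 2$ and target $\Ss^2$, it holds for every map $\T^2 \to \Ss^2$ that is not null-homotopic. Such maps can have arbitrarily small energy, as one sees by concentrating a map of degree one in a small disk.

2) For any irrational $\alpha$, the theorem applies to the real-analytic datum
$$
\uu_0 = \frac{\mathbf{n}}{|\mathbf{n}|}, \qquad \mathbf{n}(x) = (\sin x, \; \sin \alpha x, \; 1 + \cos x + \cos \alpha x).
$$
The underlying map on $\T^2$, familiar from \cite{QWZ}, covers the south pole exactly once and nondegenerately. Hence its degree is $\pm 1$.

3) The hypothesis cannot be dropped. Let $\om_j > 0$ and $|c| < 1$, and let $b = \prod_j b_j(\eu^{i \theta_j})$ with finite Blaschke products $b_j$. Then $(\sqrt{1-c^2} \, b, c) \in \Ss^2 \subset \C \times \R$ is the profile of a quasi-periodic traveling wave, as in \cite{LS}.

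4) Theorem \ref{thm:generic} refers to the topology of $C_b^\infty(\R)$. We do not decide whether small data that are analytic on $\T^\nu$, with Diophantine $\om$, evolve almost periodically.
\end{remarks*}

The obstruction is not special to \eqref{eq:HWM}. It also appears for the Heisenberg ferromagnet equation, which governs the unit tangent of a vortex filament. For this equation we make no claim about global existence.

\begin{thm}[Heisenberg ferromagnet] \label{thm:heis}
Let $\om \in \R^\nu$ be non-resonant. Suppose that $\uu \in C^\infty([0,\infty) \times \T^\nu; \Ss^2)$ solves $\pt_t \uu = \uu \times (\om \cdot \nabla)^2 \uu$ and has a nonzero Chern number. Then $\{ \uu(t) : t \geq 0 \}$ is not relatively compact in $H^1(\T^\nu)$. In particular, it is unbounded in $H^s(\T^\nu)$ for every $s > 1$.
\end{thm}

\section{Road map and remarks}

\subsection{The explicit formula}
The explicit formula on $\T$ in \cite{GL26a}, like its predecessors in \cite{GG15, Ge}, iterates the backward shift on a Hardy space. For $\nu \geq 2$ the frequencies $n \cdot \om$ are dense, and there is no such shift. We use instead the projections $\Pi_\eta$ onto the half-spaces $\{ n \cdot \om \geq \eta \}$ and the Toeplitz operators $T_\eta = \Pi_\eta \Wb_0 \Pi_\eta$. The solution is given by
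\be \label{eq:EF} \tag{EF}
\boxed{\wh{\Wb}_n(t) = \wh{\Fb}_n(n \cdot \om), \quad \mbox{where} \quad \pt_\eta \Fb = -it \, T_\eta \Fb, \quad \Fb(0) = \Pi_0 \Wb_0}
\ee
for $n \cdot \om \geq 0$. Thus the time $t$ is a coupling constant in a linear Schr\"odinger equation, and each mode freezes when the moving edge $n \cdot \om = \eta$ reaches it.

\subsection{Global well-posedness}
Regularity in $x$ amounts to decay of $\Pi_\eta \Fb(\eta)$ as $\eta \to \infty$. We transfer this question to the operator $X^* + t T_{\Ub_0}$ on the Hardy space of the line, which appears in \cite{GL25}. Up to smoothing terms, this operator is multiplication by the matrix $x + t \Ub_0(x)$, whose eigenvalues $x \pm t$ have simple zeros. Hence it can be inverted with a finite loss of derivatives, once its kernel is known to be trivial. For the kernel we adapt the argument of G\'erard and Lenzmann that rules out eigenvalues; see \cite{GL25} and \cite[Lemma 7.1]{GL26a}.

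\subsection{Failure of almost periodicity}
The drift law \eqref{eq:drift} is a short computation. By itself it does not prevent recurrence in $L^2$, since a tiny mass at a very distant mode could carry the whole moment. We exclude this with a matching \emph{upper} bound derived from \eqref{eq:EF}.

For Theorem \ref{thm:generic}, we modulate the datum with a very small frequency in $\Gamma$. In the limit, the phase of the modulation becomes an extra variable, in which we again find a linear drift. Baire's theorem then finishes the proof, much as in the study of generic norm growth for the Szeg\H{o} equation \cite{GG17}.

The following picture may be helpful, although the proofs do not rely on it. The operator $T_\eta$ is the half-space Hamiltonian of a Chern insulator with bulk spectrum $\{\pm 1\}$. By the bulk--edge correspondence \cite{Ha, KRS}, it carries a quantized edge current across the gap $(-1,1)$. For \eqref{eq:HWM}, this gap is the range of soliton velocities, and a soliton of velocity $c$ has energy proportional to $1-c^2$. The factor $\frac{2}{3\pi} = \frac{1}{2\pi} \int_{-1}^1 (1-c^2) \, dc$ in \eqref{def:v} reflects the shearing of a gas of solitons of all these velocities.

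\section{Notation and preliminaries}

\subsection{Functions on $\T^\nu$}
Unless stated otherwise, $\om \in \R^\nu$ is arbitrary. We equip $L^2 = L^2(\T^\nu; \C^{d \times d})$ with $\langle \Fb | \Gb \rangle = \Mean \, \Tr(\Fb \Gb^*)$ and the norm $\| \cdot \|$. Matrix-valued functions act on $L^2$ by left multiplication, and $L^\infty$-norms refer to the operator norm of matrices. We set $\Pi_\eta = \one_{[\eta, \infty)}(D)$. A map $\Wb$ into $\Gr$ satisfies $\wh{\Wb}_{-n} = \wh{\Wb}_n^*$ and
\be \label{eq:energy}
\| \Wb \|^2 = d, \qquad E[\Wb] = \sum_{n \cdot \om > 0} (n \cdot \om) |\wh{\Wb}_n|^2 = \int_0^\infty \| \Pi_\eta \Wb \|^2 \, d\eta.
\ee
Let $\Wb$ be a smooth solution of \eqref{eq:HWMo}, and let $w : \Z^\nu \to \R$ be even and of polynomial growth. Then
\be \label{eq:cubic}
\frac{d}{dt} \sum_n w(n) |\wh{\Wb}_n|^2 = -i \sum_{p+q+r=0} \gamma(p,q,r) \, |q \cdot \om| \, w(r),
\ee
where $\gamma(p,q,r) = \Tr(\wh{\Wb}_p [\wh{\Wb}_q, \wh{\Wb}_r])$ is alternating. The choice $w(n) = |n \cdot \om|$ gives conservation of energy. Local existence is proved in Appendix \ref{app:local}.

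\subsection{The Hardy space on the line}
We write $\wh{g}(\xi) = \int \eu^{-ix\xi} g(x) \, dx$. Let $\Pi_\pm$ be the projections of $L^2(\R; \C^{d \times d})$ onto the subspaces $L^2_\pm$ of functions with spectrum in $\pm[0,\infty)$. On $L^2_+$ we define the closed operator $X^*$ and the boundary value $I_+$ by
$$
\wh{X^* g}(\xi) = i \pt_\xi \wh{g}(\xi) \quad (\xi > 0), \qquad I_+(g) = \wh{g}(0^+),
$$
on the domain $\dom(X^*) = \{ g \in L^2_+ : \wh{g} \in H^1(0,\infty) \}$. For $g \in \dom(X^*)$, we have
\be \label{eq:X}
x g = X^* g + \frac{i}{2\pi} I_+(g), \qquad \mathrm{Im} \langle X^* g | g \rangle = -\frac{1}{4\pi} |I_+(g)|^2.
\ee
For $\Vb \in C_b^\infty(\R; \Gr)$, let $T_\Vb = \Pi_+ \Vb$ and $H_\Vb = \Pi_- \Vb$ be the Toeplitz and Hankel operators on $L^2_+$. Then $T_\Vb$ is self-adjoint, $H_\Vb^* = \Pi_+ \Vb$ on $L^2_-$, and $\Vb^2 = \one_d$ gives $T_\Vb^2 = I - H_\Vb^* H_\Vb$.

\begin{lem} \label{lem:hankel}
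For every $m$, the operators $H_\Vb$ and $H_\Vb^*$ are bounded from $L^2_\pm$ to $H^m(\R)$, uniformly for $\Vb$ in bounded subsets of $C_b^\infty$.
\end{lem}

\begin{proof}
For $\lambda \geq 1$, mollify $\Vb$ to get $\Vb_\lambda$ with spectrum in $(-\lambda, \lambda)$ and $\| \Vb - \Vb_\lambda \|_{L^\infty} \lesssim \lambda^{-m-1}$. If $g \in L^2_+$, then $\Vb_\lambda g$ has no frequencies below $-\lambda$. So the part of $H_\Vb g$ at these frequencies has norm $\lesssim \lambda^{-m-1} \| g \|_{L^2}$. Now sum over dyadic $\lambda$. The adjoint is treated in the same way.
\end{proof}

\subsection{Density of quasi-periodic maps}
We call $\Ub$ \emph{smoothly quasi-periodic} if $\Ub(x) = \Wb(x\om)$ for some $\nu$, some non-resonant $\om$, and some $\Wb \in C^\infty(\T^\nu)$.

\begin{lem} \label{lem:dense}
The smoothly quasi-periodic maps with $\om \in \Gamma^\nu$ are dense in $\AP_\Gamma$.
\end{lem}

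\begin{proof}
The Bochner--Fej\'er polynomials of $\Ub \in \AP_\Gamma$ are Hermitian, have frequencies in $\Gamma$, and converge uniformly to $\Ub$; see \cite{Be}. Their kernels are positive with mean one, so they are bounded in $C_b^\infty$. By interpolation they converge in $C_b^\infty$. The frequencies of each polynomial generate a free subgroup of $\Gamma$, whose basis we take as $\om$. It remains to compose with the sign function of Hermitian matrices, which retracts a neighborhood of $\Gr$ smoothly onto $\Gr$.
\end{proof}

\section{Lax pair structure}

For $\eta \in \R$ and a smooth Hermitian-valued function $\Zb$ on $\T^\nu$, we define
$$
T^\Zb_\eta = \Pi_\eta \Zb \Pi_\eta, \qquad B^\Zb_\eta = -i \int_\eta^\infty T^\Zb_{\eta'} \, d\eta'.
$$
With the abbreviation $\xi_n = n \cdot \om - \eta$, their matrices in the Fourier basis are
\be \label{eq:entries}
T^\Zb_\eta(n,p) = \one_{\{\xi_n, \xi_p \geq 0\}} \wh{\Zb}_{n-p}, \qquad B^\Zb_\eta(n,p) = -i \min(\xi_n, \xi_p)_+ \wh{\Zb}_{n-p}.
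\ee
Thus $T^\Zb_\eta$ is self-adjoint on $L^2$ and bounded on every $H^m$, uniformly in $\eta$. It is strongly continuous in $\eta$ outside a countable set. The operator $B^\Zb_\eta : H^{m+1} \to H^m$ is skew-symmetric, and its rows and columns with $\xi_n \leq 0$ vanish.

In this section, $\Wb \in C^\infty(I \times \T^\nu; \Gr)$ solves \eqref{eq:HWMo} on an interval $I \ni 0$. We write $T_\eta(t)$ and $B_\eta(t)$ for the operators with $\Zb = \Wb(t)$. For $\nu = 1$ and $\eta = 0$, they form the Lax pair of \cite{GL26a}.

\begin{lem}[Lax equation] \label{lem:lax}
We have $\pt_t T_\eta = [B_\eta, T_\eta]$ for all $\eta \in \R$, and
\be \label{eq:PiW}
\pt_t \Pi_0 \Wb = B_0 \Pi_0 \Wb.
\ee
\end{lem}

\begin{proof}
Only entries with $\xi_n, \xi_p \geq 0$ can be nonzero. For these,
$$
[B_\eta, T_\eta](n,p) = -i \sum_{\xi_q \geq 0} \big ( \min(\xi_n, \xi_q) - \min(\xi_q, \xi_p) \big ) \wh{\Wb}_{n-q} \wh{\Wb}_{q-p}.
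$$
The bracket vanishes if $\xi_q < 0$, so we may sum over all $q$. It equals
$$
\tfrac 1 2 \big ( \xi_n - \xi_p - |\xi_n - \xi_q| + |\xi_q - \xi_p| \big ).
$$
The term $\xi_n - \xi_p$ contributes nothing, because $\Wb^2 = \one_d$. The other two terms give the Fourier coefficient of $-\frac i 2 [\Wb, |D| \Wb]$ at $n-p$. This proves the Lax equation. For \eqref{eq:PiW}, apply it to the constant $\one_d$, using $T_0 \one_d = \Pi_0 \Wb$ and $B_0 \one_d = 0$.
\end{proof}

\subsection{Explicit formula}
Fix $t \in I$. For $s$ between $0$ and $t$, we define $\Gb(s, \eta)$ for $\eta \geq 0$ by
\be \label{def:G}
\pt_\eta \Gb = -i(t-s) T_\eta(s) \Gb, \qquad \Gb(s,0) = \Pi_0 \Wb(s).
\ee
The Dyson series solves this equation in every $H^m$. The solution is smooth in $s$, and it is locally Lipschitz in $\eta$ together with its $s$-derivatives. The propagator is unitary on $L^2$. Note that $\Gb(t,\eta) = \Pi_0 \Wb(t)$, while $\Fb(\eta) := \Gb(0,\eta)$ is the function in \eqref{eq:EF}.

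\begin{prop}[Explicit formula] \label{prop:EF}
We have $\pt_s \Gb = B_\eta(s) \Gb$. Consequently,
\be \label{eq:EF2}
\wh{\Wb}_n(t) = \wh{\Fb}_n(\eta) \quad \mbox{for $0 \leq n \cdot \om \leq \eta$}, \qquad \| \Pi_\eta \Fb(\eta) \| = \| \Pi_\eta \Wb(t) \|.
\ee
\end{prop}

\begin{proof}
Let $\Rb = \pt_s \Gb - B_\eta \Gb$. By \eqref{eq:PiW}, we have $\Rb(s,0) = 0$. Using $\pt_\eta B_\eta = i T_\eta$ and Lemma \ref{lem:lax}, we find for almost every $\eta$ that
\begin{align*}
\pt_\eta \Rb & = i T_\eta \Gb - i(t-s) \big ( [B_\eta, T_\eta] \Gb + T_\eta \pt_s \Gb \big ) - i T_\eta \Gb + i(t-s) B_\eta T_\eta \Gb \\
& = -i(t-s) T_\eta \Rb.
\end{align*}
Hence $\Rb = 0$. The rows of $B_\eta$ with $n \cdot \om \leq \eta$ vanish, so the corresponding Fourier coefficients of $\Gb$ do not depend on $s$. Neither does $\| \Pi_\eta \Gb \|$, since $B_\eta = \Pi_\eta B_\eta \Pi_\eta$ is skew-symmetric. Comparing $s=0$ with $s=t$ gives \eqref{eq:EF2}.
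\end{proof}

Derivatives in $\theta$ commute with $\Pi_\eta$. Thus the Leibniz rule and Duhamel's formula give, by induction on $m$,
\be \label{ineq:poly}
\| \Fb(\eta) \|_{H^m} \leq C_m (1 + |t| \eta)^m,
\ee
where $C_m$ depends only on $\| \Wb_0 \|_{C^m(\T^\nu)}$.

\section{Spectral analysis of $X^* + t T_\Vb$}

\begin{lem} \label{lem:kernel}
For $\Vb \in C_b^\infty(\R; \Gr)$ and $t \in \R$, the operator $X^* + t T_\Vb$ is injective.
\end{lem}

\begin{proof}
Let $g$ belong to the kernel. By \eqref{eq:X}, we have $I_+(g) = 0$ and $xg = X^* g \in L^2$. Then $x \Vb g \in L^2$, which implies $T_\Vb g \in \dom(X^*)$ and $X^* T_\Vb g = \Pi_+(x \Vb g) = T_\Vb X^* g$. Hence the kernel is invariant under $T_\Vb$. Since $xg = -t T_\Vb g$, it is also invariant under multiplication by $x$, and $\| x^j g \|_{L^2} \leq |t|^j \| g \|_{L^2}$ for all $j$. So $g$ is supported in $[-|t|, |t|]$. Then $\wh{g}$ is entire and vanishes on $(-\infty, 0)$, whence $g = 0$.
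\end{proof}

\begin{prop}[Key estimate] \label{prop:key}
Let $\Bs \subset C_b^\infty(\R; \Gr)$ be bounded, and let $t_0 > 0$ and $m \geq 0$. There is a constant $C$ such that
$$
\| g \|_{H^m} \leq C \| (X^* + t T_\Vb) g \|_{H^{m+2}}
$$
for all $\Vb \in \Bs$, $|t| \leq t_0$, and $g \in \dom(X^*)$.
\end{prop}

\begin{proof}
Let $h = (X^* + t T_\Vb) g$, which we may assume to lie in $H^{m+2}$.

\medskip
\textbf{Step 1.} We first record a division estimate. Suppose that $f \in L^2(\R)$ and $(x-a) f = r_1 + r_2$ with $r_1 \in H^{m+1}$ and $r_2 \in C_b^{m+1}$. Then
\be \label{ineq:div}
\| f \|_{H^m} \leq C_m \big ( \| r_1 \|_{H^{m+1}} + \| r_2 \|_{C_b^{m+1}} \big ).
\ee
On $\{ |x-a| \geq 1 \}$ this is clear, since $(x-a)^{-1}$ and its derivatives are bounded and square-integrable there. The continuous function $r = r_1 + r_2$ vanishes at $a$, because $f \in L^2$. Therefore $f(x) = \int_0^1 r'(a + y(x-a)) \, dy$. By Minkowski's inequality, the $L^2$-norm of $f^{(j)}$ on $\{ |x-a| < 1 \}$ is at most $\int_0^1 y^{j-1/2} \, dy$ times that of $r^{(j+1)}$. This proves \eqref{ineq:div}.

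\medskip
\textbf{Step 2.} By \eqref{eq:X}, we have
$$
(x + t \Vb) g = h + t H_\Vb g + \frac{i}{2\pi} I_+(g), \qquad |I_+(g)|^2 \leq 4\pi \| h \|_{L^2} \| g \|_{L^2}.
$$
The smooth projections $P_\pm = \frac 1 2 (\one_d \pm \Vb)$ satisfy $P_\pm (x + t\Vb) = (x \pm t) P_\pm$. We apply \eqref{ineq:div} to $P_\pm g$ and use Lemma \ref{lem:hankel} to get
\be \label{ineq:elliptic}
\| g \|_{H^m} \leq C_m \big ( \| h \|_{H^{m+1}} + \| g \|_{L^2} \big ).
\ee

\medskip
\textbf{Step 3.} It remains to show that $\| g \|_{L^2} \leq C \| h \|_{H^2}$. If this fails, there are $\Vb_j \in \Bs$, $|t_j| \leq t_0$, and $g_j$ with $\| g_j \|_{L^2} = 1$ and $\| h_j \|_{H^2} \to 0$. By \eqref{ineq:elliptic}, the functions $\xi \wh{g}_j$ are bounded in $L^2(0,\infty)$. So are the functions $\pt_\xi \wh{g}_j$, since $X^* g_j = h_j - t_j T_{\Vb_j} g_j$. Along a subsequence, we thus have $g_j \to g$ in $L^2$, $t_j \to t$, and $\Vb_j \to \Vb \in C_b^\infty(\R; \Gr)$ locally uniformly. Then $T_{\Vb_j} g_j \to T_\Vb g$ by dominated convergence. As $X^*$ is closed, we obtain $(X^* + t T_\Vb) g = 0$ with $\| g \|_{L^2} = 1$. This contradicts Lemma \ref{lem:kernel}.
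\end{proof}

\section{Global well-posedness}

\subsection{A-priori bounds}
The constants in the next result depend neither on $\nu$ nor on $\om$.

\begin{prop} \label{prop:apriori}
Let $\Bs \subset C_b^\infty(\R; \Gr)$ be bounded and $t_0 > 0$. Suppose that $\Wb \in C^\infty(I \times \T^\nu; \Gr)$ solves \eqref{eq:HWMo}, and that all the maps $x \mapsto \Wb_0(\theta + x\om)$ belong to $\Bs$. Then
$$
\| D^m \Wb(t) \|_{L^\infty} \leq C(m, \Bs, t_0) \quad \mbox{for all $m \geq 0$ and $t \in I \cap [-t_0, t_0]$}.
$$
\end{prop}

\begin{proof}
Fix $t$. By translation, it suffices to estimate $D^m \Wb(t)$ at $\theta = 0$. We set $\Vb(s,x) = \Wb(s, x\om)$.

\medskip
\textbf{Step 1: Transfer to the line.} Let $\chi \in C_c^\infty((0,\infty))$. Let $\Gb(\eta)$ be any measurable family that is locally bounded in every $H^m(\T^\nu)$. We define $\Lambda_\chi \Gb \in L^2_+$ by
$$
\wh{\Lambda_\chi \Gb}(\xi) = \sum_{n \in \Z^\nu} \chi(n \cdot \om - \xi) \, \wh{\Gb}_n(n \cdot \om - \xi) \qquad \mbox{for $\xi > 0$}.
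$$
The $n$-th term is $O(|n|^{-\infty})$ and is supported within a fixed distance of $n \cdot \om$. Hence $\Lambda_\chi \Gb \in H^\infty(\R)$. Multiplication by $\Vb$ acts on the Fourier side as $\wh{g} \mapsto \sum_q \wh{\Wb}_q \, \wh{g}(\cdot - q \cdot \om)$. Inserting \eqref{eq:entries} with $\eta = n \cdot \om - \xi$ and $q = n-p$, so that $\xi_n = \xi$ and $\xi_p = \xi - q \cdot \om$, we obtain
\be \label{eq:transfer}
\Lambda_\chi (T_\eta(s) \Gb) = T_{\Vb(s)} \Lambda_\chi \Gb, \qquad \Lambda_\chi (B_\eta(s) \Gb) = \mathfrak{B}(s) \Lambda_\chi \Gb.
\ee
Here $\mathfrak{B}$ is the skew-symmetric operator on $L^2_+ \cap H^1$ given by
$$
\wh{\mathfrak{B} g}(\xi) = -i \sum_q \min(\xi, \xi - q \cdot \om)_+ \, \wh{\Wb}_q \, \wh{g}(\xi - q \cdot \om).
$$
Now let $g_\chi = \Lambda_\chi \Fb$ with $\Fb$ from \eqref{eq:EF}. Since $\Fb$ is locally Lipschitz in $\eta$, we have $g_\chi \in \dom(X^*)$. The equation for $\Fb$, together with \eqref{eq:transfer} and \eqref{eq:EF2}, gives
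\be \label{eq:gchi}
(X^* + t T_{\Vb(0)}) g_\chi = -i g_{\chi'}, \qquad I_+(g_\chi) = (\chi(D) \Wb(t))(0).
\ee

\medskip
\textbf{Step 2: A uniform bound.} We claim that, for every $m$,
\be \label{ineq:gchi}
\| g_\chi \|_{H^m} \leq C(m, \Bs) \| \chi \|_{L^2}.
\ee
Let $g(s) = \Lambda_\chi \Gb(s, \cdot)$ with $\Gb$ from \eqref{def:G}, so that $g(0) = g_\chi$. By Lemma \ref{lem:lax} and Proposition \ref{prop:EF}, each $T_\eta^j \Gb$ solves $\pt_s (T_\eta^j \Gb) = B_\eta T_\eta^j \Gb$. In view of \eqref{eq:transfer} and the skew-symmetry of $\mathfrak{B}$, the numbers $\langle T_{\Vb(s)}^j g(s) | g(s) \rangle$ do not depend on $s$. By Weierstrass's theorem and $H_\Vb^* H_\Vb = I - T_\Vb^2$, the same is true of
$$
N_\eps = \big \langle (H_{\Vb(s)}^* H_{\Vb(s)} + \eps)^{-1} g(s) \, | \, g(s) \big \rangle \qquad \mbox{for each $\eps > 0$}.
$$
At $s=t$, we have $\wh{g}(t,\xi) = \sum_n \chi(n \cdot \om - \xi) \wh{\Wb}_n(t)$ for $\xi > 0$. This means that $g(t) = H_{\Vb(t)}^* \varphi$, where $\varphi \in L^2_-$ is defined by $\wh{\varphi}(\xi) = \chi(-\xi) \one_d$. Hence $N_\eps \leq \| \varphi \|_{L^2}^2$. At $s=0$, we use the Cauchy--Schwarz inequality and let $\eps \to 0$. For all $f \in L^2_+$, this yields
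$$
|\langle g_\chi | f \rangle| \leq \| \varphi \|_{L^2} \| H_{\Vb(0)} f \|_{L^2} \leq C(m, \Bs) \| \chi \|_{L^2} \| f \|_{H^{-m}}.
$$
The last step is the dual of Lemma \ref{lem:hankel}. This proves \eqref{ineq:gchi}.

\medskip
\textbf{Step 3: Iteration.} Let $j \geq 1$. Repeated use of Proposition \ref{prop:key} and \eqref{eq:gchi}, followed by \eqref{ineq:gchi}, shows that
$$
\| g_\chi \|_{L^2} + \| g_{\chi'} \|_{L^2} \lesssim \| g_{\chi^{(j)}} \|_{H^{2j}} \lesssim \| \chi^{(j)} \|_{L^2}.
$$
From \eqref{eq:X} and \eqref{eq:gchi}, we have $|I_+(g_\chi)|^2 \leq 4\pi \| g_{\chi'} \|_{L^2} \| g_\chi \|_{L^2}$. Therefore
$$
|(\chi(D) \Wb(t))(0)| \leq C(j, \Bs, t_0) \| \chi^{(j)} \|_{L^2}.
$$
We take $j = m+1$ and $\chi(\eta) = \eta^m \chi_0(2^{-l} \eta)$ with $l \geq 0$, where $\chi_0$ generates a dyadic partition of unity. The right-hand side is $O(2^{-l/2})$, which is summable. Negative frequencies are handled by taking adjoints. The remaining low-frequency part of $D^m \Wb(t)$ is a convolution of $\Vb(t)$ with a fixed Schwartz function, so it is bounded.
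\end{proof}

\begin{prop} \label{prop:torus}
For all $\om \in \R^\nu$ and $\Wb_0 \in C^\infty(\T^\nu; \Gr)$, the solution of \eqref{eq:HWMo} is global. It depends continuously on $(\om, \Wb_0)$ in $C^\infty(\T^\nu)$, locally uniformly in time.
\end{prop}

\begin{proof}
Let $t \in I \cap [-t_0,t_0]$. For $l \geq 0$, let $\Wb^{(l)}$ be the part of $\Wb(t)$ with $2^l \leq 1 + n \cdot \om < 2^{l+1}$. By \eqref{eq:EF2} and \eqref{ineq:poly}, we have $\| \Wb^{(l)} \|_{H^{2m}} \lesssim 2^{2ml}$. Proposition \ref{prop:apriori} gives $\| \Wb^{(l)} \| \lesssim 2^{-(2m+2)l}$. By interpolation, $\| \Wb^{(l)} \|_{H^m} \lesssim 2^{-l}$. Summing over $l$ and taking adjoints, we bound $\| \Wb(t) \|_{H^m}$, uniformly for $(\om, \Wb_0)$ in bounded sets. Both claims now follow from Lemma \ref{lem:lwp} and interpolation.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gwp}}
For $R \geq 1$, choose a smooth periodic function $\psi_R : \R \to \R$ with $\psi_R(x) = x$ on $[-R,R]$, such that $\psi_R'$ stays bounded in $C_b^\infty$. The periodic data $\Ub_0 \circ \psi_R$ form a bounded subset of $C_b^\infty$. By Propositions \ref{prop:apriori} and \ref{prop:torus} with $\nu = 1$, their solutions are global and are bounded in $C_b^\infty$ on compact time intervals. The equation bounds their time derivatives as well.

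By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly with all derivatives as $R \to \infty$. Dominated convergence in the integral defining $|D|$ shows that the limit solves \eqref{eq:HWM}. The limit inherits the bounds.

Lemma \ref{lem:stability} gives uniqueness. It also shows that the flow is continuous into the uniformly local $L^2$-space, and interpolation then yields (i). Item (iii) follows from Proposition \ref{prop:torus} and uniqueness. Item (ii) holds for smoothly quasi-periodic data by (iii) and \eqref{eq:cubic}. It extends to $\AP_\Gamma$ by (i) and Lemma \ref{lem:dense}. \hfill $\Box$

\section{Derivatives along families of solutions}

In this section, $\Wb$ is a family of global solutions of \eqref{eq:HWMo} that depends smoothly on a real parameter $a$. We write $\Zb = \pt_a \Wb$ and $\Zb_0 = \Zb(0)$. One example is $\Wb(t, \theta + a e)$ with $e \in \R^\nu$. Another arises from data that depend smoothly on $a \in \T$, by applying Proposition \ref{prop:torus} on $\T^{\nu+1}$ with the frequency vector $(\om, 0)$.

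\subsection{A ballistic upper bound}

\begin{lem} \label{lem:ballistic}
For all $t \in \R$ and $\sigma > 0$, we have
$$
\Big ( \sum_{n \cdot \om \geq 0} \frac{|\wh{\Zb}_n(t)|^2}{\sigma + n \cdot \om} \Big )^{1/2} \leq \sigma^{-1/2} \| \Zb_0 \| + 2 |t| \, \| \Zb_0 \|_{L^\infty} E[\Wb_0]^{1/2}.
$$
\end{lem}

\begin{proof}
Differentiating \eqref{eq:EF} gives $\pt_\eta \pt_a \Fb = -it \, T_\eta \pt_a \Fb - it \, \Pi_\eta \Zb_0 \Pi_\eta \Fb$. By Duhamel's formula and the second identity in \eqref{eq:EF2},
$$
\| \pt_a \Fb(\eta) \| \leq \| \Zb_0 \| + |t| \, \| \Zb_0 \|_{L^\infty} \int_0^\eta \| \Pi_{\eta'} \Wb(t) \| \, d\eta'.
$$
The first identity in \eqref{eq:EF2} shows that
$$
\sum_{n \cdot \om \geq 0} \frac{|\wh{\Zb}_n(t)|^2}{\sigma + n \cdot \om} = \int_0^\infty \sum_{0 \leq n \cdot \om \leq \eta} |\wh{\Zb}_n(t)|^2 \, \frac{d\eta}{(\sigma + \eta)^2} \leq \int_0^\infty \frac{\| \pt_a \Fb(\eta) \|^2}{(\sigma + \eta)^2} \, d\eta.
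$$
We conclude with Hardy's inequality $\| \eta^{-1} \int_0^\eta f \|_{L^2(0,\infty)} \leq 2 \| f \|_{L^2(0,\infty)}$, together with \eqref{eq:energy} and conservation of energy.
\end{proof}

\subsection{A quantity that grows linearly}
For Hermitian-valued $\Zb$, we define the real number
\be \label{def:Q}
Q(\Wb, \Zb) = \int_0^\infty \langle \Zb \Pi_\eta \Wb \, | \, \Pi_\eta \Wb \rangle \, d\eta = \sum_{p,q} \min(p \cdot \om, q \cdot \om)_+ \Tr \big ( \wh{\Zb}_{p-q} \wh{\Wb}_q \wh{\Wb}_p^* \big ).
\ee

\begin{lem} \label{lem:Q}
The following statements hold.
\begin{enumerate}
\item[(i)] For all $t \in \R$, we have
$$
\langle \Pi_0 \Zb(t) | \Pi_0 \Wb(t) \rangle = \langle \Pi_0 \Zb_0 | \Pi_0 \Wb_0 \rangle - i t \, Q(\Wb_0, \Zb_0).
$$
\item[(ii)] Let $\Wb \in C^\infty(\T^\nu; \Gr)$ with $E[\Wb] > 0$. Then $\Yb = \sgn(D) \Wb$ is skew-Hermitian, and $Q(\Wb, [\Wb, \Yb]) < 0$.
\end{enumerate}
\end{lem}

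\begin{proof}
We use a version of the trace per unit length from the theory of edge states \cite{KRS}.

\medskip
\textbf{Step 1.} Consider measurable families $A = (A_\eta)_{\eta \in \R}$ of matrices $A_\eta(n,p) \in \C^{d \times d}$ that vanish unless $\xi_n, \xi_p \geq 0$, and that satisfy
$$
A_{\eta + q \cdot \om}(n+q, p+q) = A_\eta(n,p) \quad \mbox{for all $q \in \Z^\nu$}.
$$
We say that $A$ has order $m$ if $|A_\eta(n,p)| \lesssim_M \langle n-p \rangle^{-M} \langle \xi_n \rangle^m$ for all $M$. Orders add under products. By \eqref{eq:entries}, the family $T^\Zb$ has order $0$ and $B^\Zb$ has order $1$. The family $K_\eta = \Pi_\eta - T_\eta^2$ commutes with $T_\eta$. Since $\Wb^2 = \one_d$, its entries are
$$
K_\eta(n,p) = \sum_{\xi_q < 0} \wh{\Wb}_{n-q} \wh{\Wb}_{q-p} \qquad \mbox{for $\xi_n, \xi_p \geq 0$}.
$$
In this sum $|\om| |n-q| \geq \xi_n$, so $K$ has every negative order.

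For families of order $-2$, we define $\Ts(A) = \int_\R \Tr \, A_\eta(0,0) \, d\eta$. If the orders of $A$ and $A'$ add up to $-2$, then the substitution $\eta \mapsto \eta + n \cdot \om$ gives
$$
\Ts(AA') = \sum_n \int \Tr \big ( A_\eta(0,n) A'_\eta(n,0) \big ) d\eta = \sum_n \int \Tr \big ( A'_\eta(0,-n) A_\eta(-n,0) \big ) d\eta = \Ts(A'A).
$$
Carrying out the integration in $\eta$, we also find
$$
\Ts(T^\Zb K) = \sum_{n,r} \big ( \min(0, n \cdot \om) - r \cdot \om \big )_+ \Tr \big ( \wh{\Zb}_{-n} \wh{\Wb}_{n-r} \wh{\Wb}_r \big ) = Q(\Wb, \Zb),
$$
where we set $p = -r$ and $q = n-r$ in the last step. In particular, $\Ts(K) = E[\Wb]$.

\medskip
\textbf{Step 2.} Differentiating \eqref{eq:PiW} in $a$ and using the skew-symmetry of $B_0$, we get
$$
\frac{d}{dt} \langle \Pi_0 \Zb | \Pi_0 \Wb \rangle = \langle B_0^\Zb \Pi_0 \Wb | \Pi_0 \Wb \rangle = -i \, Q(\Wb, \Zb).
$$
Lemma \ref{lem:lax} gives $\pt_t K = [B,K]$ and $\pt_t T^\Zb = [B, T^\Zb] + [B^\Zb, T]$. Since $[T,K] = 0$, it follows that
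$$
\pt_t (T^\Zb K) = [B, T^\Zb K] + [B^\Zb K, T].
$$
The trace $\Ts$ vanishes on both commutators. Hence $Q(\Wb, \Zb)$ is constant in time, which proves (i).

\medskip
\textbf{Step 3.} We have $\wh{\Yb}_{-n} = -\wh{\Yb}_n^*$, so $\Yb$ is skew-Hermitian. For $\xi_n, \xi_p \geq 0$, the Fourier coefficient of $[\Wb, \Yb]$ at $n-p$ equals
$$
\sum_q \big ( \sgn(\xi_q - \xi_p) - \sgn(\xi_n - \xi_q) \big ) \wh{\Wb}_{n-q} \wh{\Wb}_{q-p}.
$$
The bracket equals $-2$ when $\xi_q < 0$. Thus $T^{[\Wb,\Yb]} = [T, T^\Yb] - 2K$, where $T^\Yb_\eta = \Pi_\eta \Yb \Pi_\eta$. Because $[T, T^\Yb] K = [T, T^\Yb K]$, we obtain
$$
Q(\Wb, [\Wb, \Yb]) = -2 \, \Ts(K^2) = -2 \int_\R \sum_n |K_\eta(0,n)|^2 \, d\eta.
$$
This is negative, since $\Ts(K) = E[\Wb] > 0$.
\end{proof}

\section{The topological obstruction}

\subsection{Proof of Theorem \ref{thm:top}}
We write $E = E[\Wb_0]$.

\medskip
\textbf{Step 1: The drift law.} Fix $l$ and set $s_n = \sgn(n \cdot \om)$. We apply \eqref{eq:cubic} with $w(n) = \frac 1 2 s_n n_l$ and antisymmetrize in $q$ and $r$. This gives
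$$
\frac{d}{dt} \sum_{n \cdot \om > 0} n_l |\wh{\Wb}_n|^2 = -\frac{i}{4} \sum_{p+q+r=0} \gamma \beta \, s_q s_r, \qquad \beta = (q \cdot \om) r_l - (r \cdot \om) q_l.
$$
On the set $p+q+r=0$, the function $\beta$ is alternating in $(p,q,r)$. Hence $\gamma \beta$ is symmetric, and we may replace $s_q s_r$ by $\frac 1 3 (s_p s_q + s_q s_r + s_r s_p)$. Three real numbers with sum zero have signs $(+,+,-)$, $(-,-,+)$ or $(+,-,0)$ up to order, unless they all vanish. In the first three cases this average equals $-\frac 1 3$, and in the last case $\beta = 0$. Therefore
$$
\frac{d}{dt} \sum_{n \cdot \om > 0} n_l |\wh{\Wb}_n|^2 = \frac{i}{12} \sum_{p+q+r=0} \gamma \beta = -\frac{i}{6} \, \Mean \, \Tr \big ( \Wb [\om \cdot \nabla \Wb, \pt_l \Wb] \big ) = v_l,
$$
by \eqref{def:chern} and \eqref{def:v}. The Chern numbers are constant in time, so \eqref{eq:drift} follows.

\medskip
\textbf{Step 2: The upper bound.} Let $e \in \R^\nu$ be a unit vector and let $S \subset \{ n \cdot \om > 0 \}$. We use Lemma \ref{lem:ballistic} with $\Zb = e \cdot \nabla \Wb$. By the Cauchy--Schwarz inequality,
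\be \label{ineq:CS}
\sum_{n \in S} |e \cdot n| |\wh{\Wb}_n(t)|^2 \leq \big ( C \sigma^{-1/2} + 2 L E^{1/2} |t| \big ) \Big ( \sigma d + \sum_{n \in S} (n \cdot \om) |\wh{\Wb}_n(t)|^2 \Big )^{1/2}.
\ee
Taking $\sigma = 1$ and $S = \{ n \cdot \om > 0 \}$, we obtain $\| \Wb(t) \|_{H^{1/2}}^2 \lesssim 1 + |t|$.

From now on, assume that some Chern number is nonzero, so that $\vv \neq 0$. Then \eqref{eq:drift} gives the reverse bound. Item (i) follows, using $\| \Wb \|_{H^{1/2}}^{2s} \leq \| \Wb \|^{2s-1} \| \Wb \|_{H^s}$ for $s \geq \frac 1 2$.

\medskip
\textbf{Step 3: Cascade and absence of recurrence.} Take $e = \vv/|\vv|$ and $S = \{ n \cdot \om > 0, \; |n| \geq \delta |t| \}$. The modes with $|n| < \delta |t|$ contribute at most $\delta |t| d = \frac 1 2 |\vv| |t|$ to the $e$-component of \eqref{eq:drift}. Hence the left-hand side of \eqref{ineq:CS} is at least $\frac 1 2 |\vv| |t| - C$. We choose $\sigma = 1/|t|$, divide by $|t|$, and let $|t| \to \infty$. This proves (ii).

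By (ii) and conservation of energy, we have for every fixed $R$ that
$$
\limsup_{|t| \to \infty} \sum_{n \cdot \om > 0, \; |n| \leq R} (n \cdot \om) |\wh{\Wb}_n(t)|^2 \leq E - \eps_0.
$$
Thus every weak limit point has energy at most $E - \eps_0$. It can be neither $\Wb_0$ nor a limit point in $\Es$, since these have energy $E$. This proves (iii). \hfill $\Box$

\subsection{Proof of Theorem \ref{thm:heis}}
Let $\pt = \om \cdot \nabla$, and choose $l$ with $v_l \neq 0$. Let $P_R$ be the projection onto the modes $|n| \leq R$, and define
$$
J_R(t) = \sum_{0 < |n| \leq R} \frac{n_l}{n \cdot \om} |\wh{\uu}_n(t)|^2.
$$
For each $R$, this function is bounded in $t$, since $|\uu| = 1$. We write the equation as $\pt_t \uu = \pt(\uu \times \pt \uu)$ and integrate by parts to find
$$
J_R' = -2 \, \Mean \big ( P_R \pt_l \uu \cdot (\uu \times \pt \uu) \big ).
$$
Now $\Mean(\pt_l \uu \cdot (\uu \times \pt \uu)) = \frac 1 \pi \sum_j \om_j c_{jl} = \frac 3 2 v_l$. Therefore
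$$
|J_R' + 3 v_l| \leq 2 \| (I - P_R) \pt_l \uu \| \, \| \pt \uu \|.
$$
If the orbit were relatively compact in $H^1$, the right-hand side would be at most $|v_l|$ for some $R$ and all $t \geq 0$. Then $J_R$ would be unbounded, a contradiction. \hfill $\Box$

\section{Generic failure of almost periodicity}

This section contains the proof of Theorem \ref{thm:generic}. Since $\Gamma$ is not cyclic, it has nonzero elements arbitrarily close to $0$. The integral in \eqref{def:Q} makes sense in $B^2$ for almost periodic functions, with $\Pi_\eta$ projecting onto the frequencies $\lambda \geq \eta$. In this way $Q(\Ub, \Zb)$ is continuous with respect to $\Ub \in \Es$ and $\Zb \in L^\infty$.

\medskip
\textbf{Step 1: Localization.} Let $\Ub_* \in \AP_\Gamma$ be nonconstant and smoothly quasi-periodic, and set $\Yb = \sgn(D) \Ub_*$. By Lemma \ref{lem:Q}(ii), there are $\kappa, M > 0$ and an open neighborhood $\Ns \subset \AP_\Gamma$ of $\Ub_*$ such that
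\be \label{ineq:N}
Q(\Ub, [\Ub, \Yb]) \leq -\kappa \quad \mbox{and} \quad E[\Ub] \leq M \qquad \mbox{for all $\Ub \in \Ns$}.
\ee
The maps $\Ub_*$ are dense by Lemma \ref{lem:dense}, so the sets $\Ns$ cover a dense open set. By Banach's category theorem \cite[Chapter 16]{Ox}, it suffices to show that the data with almost periodic solutions form a meagre subset of each $\Ns$. We put
$$
L = 2 \| \Yb \|_{L^\infty}, \qquad \eps = \frac{\kappa}{8 L M^{1/2}}.
$$

\medskip
\textbf{Step 2: Uniformly recurrent data.} For $\ell \in \N$, let $\mathscr{F}_\ell$ be the set of $\Ub_0 \in \AP_\Gamma$ such that every closed interval of length $\ell$ contains a time $\tau$ with $\| \Phi_\tau(\Ub_0) - \Ub_0 \|_\Es \leq \eps$. This set is closed by Theorem \ref{thm:gwp}(i). Since the norm $\| \Ub(t) \|_\Es$ is conserved, we have
$$
\| \Ub(\tau) - \Ub_0 \|_\Es^2 = 2 \, \mathrm{Re} \langle \Ub_0 - \Ub(\tau) | \Ub_0 \rangle_\Es \leq 2 \| \Ub(\tau) - \Ub_0 \|_{B^2} \| (1+|D|) \Ub_0 \|_{B^2}.
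$$
Hence, if $\Ub$ is almost periodic with values in $B^2$, then $\Ub_0 \in \mathscr{F}_\ell$ for some $\ell$. It remains to show that $\mathscr{F}_\ell \cap \Ns$ has empty interior. Suppose instead that it contains a nonempty open set $\Os$.

\medskip
\textbf{Step 3: Slow modulation.} Choose a smoothly quasi-periodic $\Ub_0 \in \Os$. We regard $\Ub_0$ and $\Yb$ as smooth functions on a common torus $\T^\nu$, with non-resonant $\om \in \Gamma^\nu$. For $\delta > 0$, we define a smooth map $\T^{\nu+1} \to \Gr$ by
$$
\Wb_0(\theta, a) = \eu^{-\delta \cos(a) \Yb(\theta)} \, \Ub_0(\theta) \, \eu^{\delta \cos(a) \Yb(\theta)}.
$$
We fix $\delta$ so small that the maps $x \mapsto \Wb_0(x\om, a + \mu x)$ belong to $\Os$ for all $a \in \T$ and all $\mu \in \Gamma$ with $|\mu| \leq 1$. Let $\Wb^\mu$ be the solution on $\T^{\nu+1}$ with datum $\Wb_0$ and frequency vector $(\om, \mu)$, and let $D_\mu$ be the corresponding operator $D$. We write $\Wb = \Wb^0$.

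Let $t_1 > 0$. For $\mu \in \Gamma$ with $0 < |\mu| \leq 1$, the datum $\Wb_0(x\om, \mu x)$ lies in $\mathscr{F}_\ell$. So there is $\tau_\mu \in [t_1, t_1 + \ell]$ such that the mean value of $x \mapsto h_\mu(x\om, \mu x)$ is at most $\eps^2$, where
$$
h_\mu = \Tr \big ( \Rb_\mu (1 + |D_\mu|) \Rb_\mu \big ), \qquad \Rb_\mu = \Wb^\mu(\tau_\mu) - \Wb_0.
$$
We let $\mu \to 0$ along a sequence for which $\tau_\mu$ converges to some $\tau$. By Proposition \ref{prop:torus}, the functions $h_\mu$ converge uniformly to the corresponding function $h_0$ built from $\Wb(\tau) - \Wb_0$.

For each $(n,j) \in \Z^{\nu+1} \setminus \{0\}$, we have $n \cdot \om + j \mu \neq 0$ for all small $\mu \neq 0$. Approximating $h_0$ by trigonometric polynomials, we see that the mean values above tend to the mean of $h_0$ over $\T^{\nu+1}$. As $t_1$ was arbitrary, there are arbitrarily large times $\tau$ with
\be \label{ineq:recur}
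\frac{1}{2\pi} \int_\T \| \Wb(\tau, \cdot, a) - \Wb_0(\cdot, a) \|_\Es^2 \, da \leq \eps^2.
\ee

\medskip
\textbf{Step 4: Contradiction.} For fixed $a$, the map $\Wb(\cdot, \cdot, a)$ solves \eqref{eq:HWMo} on $\T^\nu$, and its datum lies in $\Ns$. The derivative $\Zb = \pt_a \Wb$ satisfies
$$
\Zb_0 = -\delta \sin(a) \, [\Wb_0, \Yb], \qquad \| \Zb_0 \|_{L^\infty} \leq \delta L.
$$
Consider
$$
A(\tau) = \frac{1}{2\pi} \int_\T \sin(a) \, \langle \Pi_0 \Zb(\tau) | \Pi_0 \Wb(\tau) \rangle \, da.
$$
By Lemma \ref{lem:Q}(i) and \eqref{ineq:N}, we have
$$
|A(\tau)| \geq \tfrac 1 2 \delta \kappa \tau - C.
$$
For an upper bound, we split the second factor as $\Wb(\tau) = \Wb_0 + (\Wb(\tau) - \Wb_0)$. The contribution of $\Wb_0$ is bounded independently of $\tau$, as we see by integrating by parts in $a$. For the remainder, we use the Cauchy--Schwarz inequality, Lemma \ref{lem:ballistic} with $\sigma = 1$, and \eqref{ineq:recur}. This yields
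$$
|A(\tau)| \leq C + 2 \delta L M^{1/2} \eps \, \tau = C + \tfrac 1 4 \delta \kappa \tau.
$$
The two bounds are incompatible for large $\tau$. The proof of Theorem \ref{thm:generic} is complete. \hfill $\Box$

\begin{appendix}

\section{Local theory and uniqueness} \label{app:local}

\begin{lem} \label{lem:lwp}
Let $\om \in \R^\nu$, and let $m > \frac \nu 2 + 1$ be an integer. Every $\Wb_0 \in C^\infty(\T^\nu; \Gr)$ generates a unique maximal solution $\Wb \in C^\infty(I \times \T^\nu; \Gr)$ of \eqref{eq:HWMo}. If $\| \Wb(t) \|_{H^m}$ is bounded on bounded subsets of $I$, then $I = \R$. Moreover, two solutions with frequency vectors $\om$ and $\om'$ satisfy
$$
\Big | \frac{d}{dt} \| \Wb - \Wb' \| \Big | \leq C \big ( \| \Wb - \Wb' \| + |\om - \om'| \big ),
$$
where $C$ depends only on $|\om|$ and on their $H^m$-norms.
\end{lem}

\begin{proof}
Let $\lambda_n = |n \cdot \om|$ and $w_n = \langle n \rangle^{2j}$ with $j \geq 1$. Since $\gamma$ is alternating, we may replace $\lambda_q w_r$ in \eqref{eq:cubic} by $\frac 1 6 \Delta$, with the alternating function
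$$
\Delta = (\lambda_q - \lambda_p)(w_r - w_q) - (\lambda_r - \lambda_q)(w_q - w_p).
$$
Suppose that $|p| \leq |q| \leq |r|$ and $p+q+r=0$. Then $|\lambda_r - \lambda_q| \lesssim |p|$ and $|w_r - w_q| \lesssim |p| \langle r \rangle^{2j-1}$, so $|\Delta| \lesssim |p| \langle q \rangle^j \langle r \rangle^j$. It follows that
$$
\Big | \frac{d}{dt} \| \Wb \|_{H^j}^2 \Big | \lesssim \Big ( \sum_p |p| |\wh{\Wb}_p| \Big ) \| \Wb \|_{H^j}^2 \lesssim \| \Wb \|_{H^m} \| \Wb \|_{H^j}^2.
$$
The same estimate holds for the Galerkin truncations to $|n| \leq N$, which are Hermitian-valued. By compactness, we obtain a smooth solution on an interval that depends only on $\| \Wb_0 \|_{H^m}$. This also gives the continuation criterion. At each $\theta$, the equation has the form $\pt_t \Wb = [\frac i 2 |D| \Wb, \Wb]$ with a skew-Hermitian generator. Hence $\Wb$ stays in $\Gr$.

The difference $\Rb = \Wb - \Wb'$ satisfies
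$$
\pt_t \Rb = -\frac i 2 \big ( [\Wb, |D| \Rb] + [\Rb, |D| \Wb'] + [\Wb', (|D| - |D'|) \Wb'] \big ).
$$
We pair this with $\Rb$. The second term drops out pointwise, and the third is $O(|\om - \om'|)$ in $L^2$. The first gives $\sum_{p+q+r=0} \Tr(\wh{\Rb}_p [\wh{\Wb}_q, \wh{\Rb}_r]) \lambda_r$. By antisymmetry, we may replace $\lambda_r$ by $\frac 1 2 (\lambda_r - \lambda_p) = O(|q|)$. This proves the difference estimate, and hence uniqueness.
\end{proof}

\begin{lem} \label{lem:stability}
Let $\Ub, \Ub' \in C^1([-t_0,t_0]; C_b^2(\R))$ be $\Gr$-valued solutions of \eqref{eq:HWM}. Let $\rho(x) = \langle x - x_0 \rangle^{-3/2}$. Then
$$
\int_\R \rho \, |\Ub(t) - \Ub'(t)|^2 \, dx \leq \eu^{C|t|} \int_\R \rho \, |\Ub(0) - \Ub'(0)|^2 \, dx,
$$
where $C$ depends only on $\sup_t \| \Ub(t) \|_{C_b^2}$, and not on $x_0$.
\end{lem}

\begin{proof}
Let $\Rb = \Ub - \Ub'$. As above, only the term $[\Ub, |D| \Rb]$ contributes. We insert the integral formula for $|D|$ and symmetrize in $x$ and $y$ to get
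$$
\frac{d}{dt} \int \rho |\Rb|^2 = \frac{i}{2\pi} \, \mathrm{p.v.} \iint \Tr \big ( \mathcal{K}(x,y) \, [(\rho^{1/2} \Rb)(y), (\rho^{1/2} \Rb)(x)] \big ) \, dx \, dy,
$$
where
$$
\mathcal{K}(x,y) = \frac{(\rho \Ub)(x) - (\rho \Ub)(y)}{(x-y)^2 \sqrt{\rho(x) \rho(y)}}.
$$
For $|x-y| \geq 1$, we have $|\mathcal{K}| \lesssim |x-y|^{-5/4}$. For $|x-y| < 1$, we have $\mathcal{K} = b(x)/(x-y) + O(1)$ with the bounded function $b = (\rho \Ub)'/\rho$. By Schur's test and the $L^2$-boundedness of truncated Hilbert transforms, the right-hand side is at most $C \int \rho |\Rb|^2$ in absolute value. Gr\"onwall's lemma finishes the proof.
\end{proof}

\end{appendix}

\end{document}
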